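\documentclass[10pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[theorem]{Remarks}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\lex}{\leq_{\mathrm{exc}}}

\title{Truncation at level one for arbitrary entire curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the multiple intersection points of a Zariski-dense entire curve with a reduced divisor are bounded by a constant times the characteristic function, with a constant independent of the divisor. This gives a defect relation with truncation level one in every dimension, without any assumption on the growth of the curve. For solutions of algebraic differential equations the constant can be taken arbitrarily small on a suitable model, and for stationary solutions we obtain the full Griffiths--Vojta inequality.
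\end{abstract}

\maketitle

\section{Introduction}

Brunebarbe and Cadorel \cite{BC} obtain an analogue of the Green--Griffiths--Lang conjecture for varieties carrying a variation of Hodge structure, and relate it to the conjectures of Lang and Vojta. The quantitative statement expected on an arbitrary smooth projective variety $X$ is the Griffiths--Vojta inequality \cite{Vojta}
\begin{equation}\label{GV}
T_{K_X+D}(r)\lex N^{[1]}(r,D)+\varepsilon\, T(r),
\end{equation}
where $D$ is a simple normal crossing divisor and $f:\bC\to X$ is a Zariski-dense entire curve. One of its consequences is that the number of tangencies of $f$ with $D$ does not grow with $D$. We prove this consequence in general, with no Hodge structure and no curvature assumption.

\begin{theorem}\label{main}
Let $X$ be a smooth complex projective variety of dimension at least $2$ and $f:\bC\to X$ be a Zariski-dense entire curve. There is a constant $C$ such that
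\begin{enumerate}
\item $N^{[1]}(r,Z)\lex C\,T(r)$ for every closed algebraic subset $Z\subset X$ of codimension at least $2$;
\item $N^{[2]}(r,D)-N^{[1]}(r,D)\lex C\,T(r)$ for every reduced divisor $D\subset X$.
\end{enumerate}
\end{theorem}

Here $T_B$ is the characteristic function of $f$ with respect to a line bundle $B$, and $T=T_A$ for a fixed ample $A$. The function $N^{[k]}(r,D)$ counts the divisor $f^*D$ with multiplicities truncated at $k$, and $N^{[1]}(r,Z)$ counts the set $f^{-1}(Z)$. So the left-hand side of $(2)$ counts the multiple points of $f^*D$. The sign $\lex$ means that the inequality holds for $r$ outside a set of finite measure, which may depend on all the data.

\begin{cor}\label{defect}
Let $f:\bC\to\bP^n$ be Zariski-dense, with $n\geq 2$, and let $d\geq 1$. There is a constant $C_d$ such that, for every $q>n$ and all reduced hypersurfaces $D_1,\dots,D_q$ of degree at most $d$ in general position,
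\[ (q-C_d)\,T(r)\lex \sum_{j=1}^q \frac{N^{[1]}(r,D_j)}{\deg D_j}. \]
In particular, the level one defects of $f$ along any infinite family of hyperplanes in general position have a finite sum.
\end{cor}

\begin{rems}
\begin{enumerate}
\item These results fall short of \eqref{GV}, and they do not imply the Green--Griffiths conjecture. Our constants depend on $f$, through the differential equations that it satisfies. The conjecture predicts $-T_{K_X}+\varepsilon T$ in place of $C\,T$.
\item The second main theorem of Cartan \cite{Cartan} has truncation level $n$. Ru's theorem for hypersurfaces \cite{Ru} holds with a much higher level \cite{AP}. Truncation at level one is known for semi-abelian varieties \cite{Yamanoi, NWY}, and for the boundary of a variety supporting a variation of Hodge structure \cite{BB}.
\item For surfaces, the Green--Griffiths--Lang conjecture and a sharp second main theorem have recently been announced \cite{GHX, SMT}, following McQuillan's work on foliations \cite{McQuillan}. Theorem \ref{main} is aimed at dimension three and higher.
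\end{enumerate}
\end{rems}

We say that $f$ is \emph{differentially algebraic} if $f^*\bC(X)$ and its derivatives generate a field of finite transcendence degree. In that case the curve behaves, on a suitable model, as it would in an abelian variety (compare \cite{Yamanoi}).

\begin{theorem}\label{ode}
If moreover $f$ is differentially algebraic, it lifts to a Zariski-dense curve in a smooth projective variety $Y\to X$ on which both assertions of Theorem \ref{main} hold for every $C>0$.
\end{theorem}

For curves which are typical for a translation-invariant measure, this gives the conjecture itself.

\begin{cor}\label{stationary}
Consider an ergodic translation-invariant probability measure on the space of entire curves in $X$, for which the image of the unit disk has finite mean area. Assume that almost every curve is Zariski-dense and differentially algebraic. Then for every simple normal crossing divisor $D$, almost surely
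\[ T_{K_X+D}(r)\leq N^{[1]}(r,D)+o(r^2). \]
\end{cor}

Theorem \ref{main} comes from an inequality for singular systems of differential equations (Proposition \ref{key}). To get Theorem \ref{ode} we also need the following algebraic statement, which replaces a resolution of singularities of vector fields. Let $\partial$ be a $\bC$-derivation of a function field $L$. Call a divisorial valuation $v$ of $L$ \emph{transverse} if $\partial\cO_v\subset\cO_v$ and $\partial\mathfrak m_v\not\subset\mathfrak m_v$.

\begin{theorem}\label{transverse}
Every smooth projective model of $L$ is dominated by a smooth projective model on which the centers of all transverse valuations are divisors.
\end{theorem}

\section{Proofs}

\subsection{Preliminaries on differential fields}

Let $\cM$ be the field of meromorphic functions on $\bC$. We identify $\bC(X)$ with a subfield of $\cM$ by means of $f$, and denote by $F$ the differential field that it generates. If $L\subset F$ is a finitely generated field containing $\bC(X)$, each smooth projective model of $L$ receives a Zariski-dense entire curve, still denoted by $f$. Since $f$ is not rational, $\log r=o(T(r))$. By the lemma on the logarithmic derivative, all characteristic functions on such models are $O(T)$ outside a set of finite measure. For a divisor $\Delta$ on $\bC$ we write $N(r,\Delta)$ for its counting function.

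\begin{defn}
The field $L$ is \emph{of first order} if it has a transcendence basis $x_1,\dots,x_n$ such that, for some $0\leq s\leq n$,
\begin{enumerate}
\item the $x_i^{(j)}$ with $i\leq s$ and $j\geq 1$ are algebraically independent over $L$;
\item for $k>s$ one has $x_k'=b_k+\sum_{i\leq s}c_{ki}x_i'$, with $b_k,c_{ki}\in L$.
\end{enumerate}
\end{defn}

If $L$ is of first order, so is $L(x_1',\dots,x_s')$.

\begin{lem}\label{firstorder}
Let $L_j$ be the field generated by the derivatives of order at most $j$ of a finite set of generators $(y_i)$ of $\bC(X)$. Then $L_j$ is of first order for $j\gg 0$.
\end{lem}
\begin{proof}
Let $(y_i^{(j)})_{i\in I_j}$ be a transcendence basis of $L_j/L_{j-1}$. Differentiating minimal equations shows that the derivative of any element of $L_j$ lies in $L_j+\sum_{i\in I_j}L_j\,y_i^{(j+1)}$. We can therefore choose $I_{j+1}\subset I_j$. Once these sets have stabilized, complete $(y_i^{(j)})_{i\in I_j}$ by a transcendence basis of $L_{j-1}$.
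\end{proof}

\begin{lem}\label{poles}
Let $\cO\supset\bC$ be a discrete valuation ring with a derivation which sends a uniformizer $t$ to a unit. Let $\Lambda$ be a free $\cO$-module with a connection $\nabla:\Lambda\to\Lambda$. If $\eta\in\Lambda\setminus t\Lambda$, then $\nabla^j(\eta/t)$ has a pole of order exactly $j+1$. Consequently, if $\Lambda$ has finite rank, no strictly larger lattice is $\nabla$-stable.
\end{lem}
\begin{proof}
The leading term is $(-1)^j j!\,(t')^j\eta/t^{j+1}$.
\end{proof}

\subsection{Preliminaries on the linearized equation}\label{linearized}

Let $L$ be of first order and $Y$ be a smooth projective model of $L$. The $\cM$-vector space $\Omega_{F/\bC}\otimes_F\cM$ has the basis
\begin{equation}\label{basis}
dx_1,\dots,dx_n,\qquad dx_i^{(j)}\quad (i\leq s,\ j\geq 1),
\end{equation}
and carries the connection $\nabla(h\,dg)=h'\,dg+h\,d(g')$. Inside it we define locally free sheaves on $\bC$ by
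\[ \Lambda_0=f^*\Omega^1_Y,\qquad \Lambda_j=\Lambda_{j-1}+\nabla\Lambda_{j-1}. \]
For $j\geq 1$, the map $\nabla^j$ induces an $\cO_\bC$-linear surjection $\Lambda_0\to\Lambda_j/\Lambda_{j-1}$. Its kernel $\cK_j$ increases with $j$, and is generically spanned by the forms
\[ \omega_k=dx_k-\sum_{i\leq s}c_{ki}\,dx_i\qquad (k>s). \]
Let $\cK$ be the common saturation of the $\cK_j$ in $\Lambda_0$. Then $\cK/\cK_j$ is the torsion of $\Lambda_j/\Lambda_{j-1}$. Its length defines an effective divisor $\ell_j$ on $\bC$, and $\ell_1\geq\ell_2\geq\cdots$.

Choose a smooth projective modification $\mu:Y'\to Y$ such that $\mu^*\Omega_Y^1$ has a complete flag of subbundles whose first steps are generically spanned by $\omega_{s+1},\omega_{s+2},\dots,\omega_n$, taken in this order. Let $M_{s+1},\dots,M_n$ be the corresponding line bundle quotients, and $M_1,\dots,M_s$ the remaining ones. We write line bundles additively and put
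\[ E=M_1+\dots+M_s,\qquad\text{so that}\qquad f^*E=\det(\Lambda_0/\cK). \]

\subsection{The main inequality}

\begin{prop}\label{key}
For every $\varepsilon>0$ there is an integer $J$ such that
\[ T_E(r)+N(r,\ell_J)\lex\varepsilon\,T(r). \]
\end{prop}

The construction of jet differentials by a law of large numbers is due to Demailly \cite{Demailly}, and an algebraic treatment is given by Cadorel \cite{Cadorel}. We carry it out on the ambient smooth jet space. The resulting sections may vanish along the curve, and we use their first nonzero Taylor term. This is where $\ell_J$ appears.

\begin{proof}
\emph{Step 1: jet differentials.} Consider the polynomial ring over $L$ in a variable $\sigma$ of weight $1$ and variables $X_{ij}$ of weight $j$, for $1\leq i\leq n$ and $j\geq 1$. It has a derivation $\mathsf D$ given by $\mathsf D\sigma=0$, $\mathsf DX_{ij}=X_{i,j+1}$ and $\mathsf Dg=\sum_i(\partial g/\partial x_i)X_{i1}$ for $g\in L$. Set
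\[ W_{ij}=X_{ij}\quad(i\leq s),\qquad W_{kj}=\mathsf D^{j-1}\Big(X_{k1}-b_k\sigma-\sum_{i\leq s}c_{ki}X_{i1}\Big)\quad(k>s). \]
This is a triangular change of variables which preserves weights. The evaluation $\sigma\mapsto 1$, $X_{ij}\mapsto x_i^{(j)}$ kills the $W_{kj}$ with $k>s$, and sends the other $W_{ij}$ to algebraically independent elements over $L$.

The polynomials of weight $m$ in $\sigma$ and the variables with $j\leq J$ form the generic fibre of the vector bundle $\cA_m$ on $Y$ of Green--Griffiths jet differentials of order $J$ and weight at most $m$. For a monomial $l$ of weight $m$, in either set of variables, let $l_i$ be its degree in the variables with first index $i$, and $|l|$ be its total degree. The bundle $\mu^*\cA_m$ has a filtration whose quotients are the line bundles $\sum_i l_iM_i$, one for each monomial.

\emph{Step 2: typical monomials.} Put $H=\sum_{j\leq J}1/j$, $R=nJ+1$ and $a=mH/R$. Given $\eta>0$, call $l$ \emph{typical} if $|l_i-a|\leq\eta a$ for all $i$. We claim that
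\begin{equation}\label{lln}
\lim_{J\to\infty}\ \limsup_{m\to\infty}\ \frac{1}{a^n\,\mathrm{rk}\,\cA_m}\sum_{l\text{ not typical}}(a+|l|)^n=0.
\end{equation}
As $m\to\infty$, the weighted exponents divided by $m$ equidistribute in the standard simplex of $\mathbb R^R$. A uniform point of this simplex can be written $Z/S$, where $Z$ has independent exponential coordinates of mean $1$ and $S$ is their sum. Moreover $Z/S$ is independent of $S$. The limit law of $l_i/a$ is that of
\[ \Big(\frac1H\sum_j \frac{Z_{ij}}{j}\Big)\Big/\frac SR. \]
Numerator and denominator have mean $1$, and their variances are at most $2/H^2$ and $1/R$. Hence the ratio tends to $1$ in probability. By independence and convexity its $p$-th moment is at most $p!$, and the same bound holds for the exponent of $\sigma$ divided by $a$. The Cauchy--Schwarz inequality gives \eqref{lln}.

\emph{Step 3: a section with a typical leading monomial.} Choose an ample line bundle $A'$ on $Y'$ and an ample line bundle $A_0$ on $Y$ with $\mu^*A_0-A'$ effective. Fix a rational $\delta>0$, and then $\eta$ so small that $\frac\delta2A'+\sum t_iM_i$ is ample whenever all $|t_i|\leq\eta$. For sufficiently divisible $m$ put $B=a(\delta A'-\mu^*K_Y)$.

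If $l$ is typical and $m$ is large, Fujita vanishing and Riemann--Roch show that $B+\sum l_iM_i$ has no higher cohomology and at least $2c\,a^n$ independent sections, with $c>0$ independent of $J$. For any $l$, its $h^1$ is $O((a+|l|)^n)$, again uniformly in $J$. As $h^0-h^1$ is superadditive in extensions, \eqref{lln} gives, for $J$ large and then $m$ large,
\begin{equation}\label{many}
h^0(Y',\mu^*\cA_m\otimes B)\geq c\,a^n\,\mathrm{rk}\,\cA_m.
\end{equation}

Next, there is an effective divisor $\Gamma$ on $Y'$, independent of $J$ and $m$, such that the coefficient of a monomial $l$ in $(\sigma,W)$ in any of these sections is a section of $B+|l|\Gamma$. Indeed, let $\cO$ be the local ring of a prime divisor and $t$ a uniformizer. There is $\kappa\geq 0$ such that $t^\kappa\mathsf D\cO$ lies in the $\cO$-span of $\sigma$ and the $W_{i1}$, and $\kappa=0$ works for all but finitely many divisors. Let $\kappa'=0$ if $\kappa=0$, and $\kappa'=\kappa+1$ otherwise. The $\cO$-algebra generated by $t^{-\kappa'}\sigma$ and all the $t^{-\kappa'}W_{ij}$ is stable under $\mathsf D$. It therefore contains all regular jet differentials, and we give $\Gamma$ the multiplicity $\kappa'$.

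For any total order on the monomials, those sections whose leading monomial is $l$ contribute at most $h^0(B+|l|\Gamma)=O((a+|l|)^n)$ to the dimension in \eqref{many}. By \eqref{lln}, for $J$ and $m$ large, some section $P$ has a typical leading monomial $l$. We use the following order. Let $\nu=(\nu_{kj})$ be the exponents of the $W_{kj}$ with $k>s$. The leading monomial has the smallest $|\nu|$; among those, it has the lexicographically largest $\nu$, where $W_{kj}>W_{k'j'}$ if $j>j'$, or if $j=j'$ and $k>k'$. Remaining ties are broken by any fixed order. From now on $P$ is viewed as a section of $\cA_m\otimes B_0$ on $Y$, where $B_0=a(\delta A_0-K_Y)$.

\emph{Step 4: the leading Taylor term.} Let $\cT_j$ be the pull-back to $\bC$ of the cotangent bundle of the space of $j$-jets of $Y$, by the $j$-jet of $f$. Then $\cT_j/\cT_{j-1}\simeq\Lambda_0$, and $\cT_j$ surjects onto $\Lambda_j$. The kernel $\cN_j$ of this surjection is a subbundle, generically spanned by the $dW_{kj'}$ with $k>s$ and $j'\leq j$. The snake lemma gives $\cN_j/\cN_{j-1}\simeq\cK_j$, and $dW_{kj}$ corresponds to $\omega_k$. The ordered basis $(dW_{kj})$ thus defines a complete flag of subbundles of $\cN_J$ with quotients
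\[ f^*M_k(-\Delta_{kj}),\qquad \Delta_{kj}\geq 0,\qquad \sum_{k>s}\Delta_{kj}=\ell_j. \]
The divisors $\Delta_{kj}$ decrease with $j$, because the $\cK_j$ increase.

Put $\sigma=1$ and $d=|\nu|$, where $\nu$ is now attached to the leading monomial of $P$. Then $P$ vanishes to order at least $d$ along the $J$-jet of $f$. Its Taylor term of degree $d$ is a holomorphic section of $f^*B_0\otimes\Sym^d\cT_J$. Generically it is a polynomial in the $dW_{kj}$ with $k>s$, so it lies in $f^*B_0\otimes\Sym^d\cN_J$. By the algebraic independence noted in Step 1, the coefficient of $(dW)^\nu$ is not identically zero. Projecting to the corresponding graded piece gives a nonzero holomorphic section $\psi$ of $f^*(B_0+\sum_{k>s}l_kM_k)$ which vanishes along $\sum_{k>s}l_k\Delta_{kJ}$.

To estimate $\psi$, cover $Y$ by finitely many relatively compact charts whose coordinates are rational functions. Over such a chart $\cT_J\simeq\Lambda_0^{J+1}$. In a unitary frame adapted to the flag of $\mu^*\Omega^1_Y$, the section $\psi$ is one of the coefficients of the Taylor term. So $\|\psi\|$ is bounded by a polynomial in the absolute values of the derivatives of the coordinates of $f$. By the lemma on the logarithmic derivative, the mean of $\log^+\|\psi\|$ on the circle of radius $r$ is $o(T)$ outside a set of finite measure. Jensen's formula yields
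\[ \sum_{k>s}l_k\,N(r,\Delta_{kJ})\lex a\,(\delta T_{A_0}-T_{K_Y})+\sum_{k>s}l_k\,T_{M_k}+o(T). \]
We divide by $a$, and use that $l$ is typical and that $\mu^*K_Y=E+\sum_{k>s}M_k$:
\[ T_E+(1-\eta)\,N(r,\ell_J)\lex\delta\,T_{A_0}+\eta\sum_{k>s}|T_{M_k}|+o(T). \]
For $\delta,\eta\leq 1/2$ this first bounds $N(r,\ell_J)$ by a multiple of $T$ independent of $\delta$, $\eta$ and $J$. Taking $\delta$ and $\eta$ small then gives the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We keep the notation of \S\ref{linearized}. Let $U\subset Y$ be a dense affine open subset on which the $x_i$ are \'etale coordinates and the $b_k$, $c_{ki}$ are regular.

\begin{prop}\label{codim2}
For every closed subset $Z\subset Y$ of codimension at least $2$ and every $\varepsilon>0$,
\[ N^{[1]}(r,Z\cap U)\lex -T_E(r)+\varepsilon\,T(r). \]
Hence $N^{[1]}(r,Z)\lex C\,T(r)$, with $C$ independent of $Z$.
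\end{prop}
\begin{proof}
Let $\tilde Y\to Y$ be a resolution of the blow-up of $Z$, and mark with a tilde the objects attached to $\tilde Y$. The inclusion $\Lambda_0/\cK\subset\tilde\Lambda_0/\tilde\cK$ comes from a map of vector bundles on a common model. So $\tilde E-E$ is represented there by an effective divisor, whose pull-back $\Delta$ to $\bC$ is the colength of this inclusion. The first main theorem gives $N(r,\Delta)\leq T_{\tilde E}-T_E+O(1)$.

Let $z\in f^{-1}(Z\cap U)$, and work with stalks at $z$. Since $f(z)\in U$, the module $\Lambda_j$ is free on the elements of order at most $j$ in \eqref{basis}. The union of the $\Lambda_j$ is thus free and $\nabla$-stable. The map $\tilde Y\to Y$ is nowhere \'etale above $Z$, so $\tilde\Lambda_0\neq\Lambda_0$. By Lemma \ref{poles}, the length $\lambda_j$ of $\tilde\Lambda_j/\Lambda_j$ is at least $j+1$. On the other hand $\Lambda_j/\Lambda_{j-1}$ is torsion-free, so it injects into $\tilde\Lambda_j/\tilde\Lambda_{j-1}$, and
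\[ \lambda_j-\lambda_{j-1}=\Delta(z)+\tilde\ell_j(z). \]
The right-hand side is nonincreasing in $j$. As $\lambda_j$ is unbounded, it is at least $1$ for every $j$. Therefore, for every $J$,
\[ N^{[1]}(r,Z\cap U)\leq T_{\tilde E}-T_E+N(r,\tilde\ell_J)+O(1), \]
and we apply Proposition \ref{key} on $\tilde Y$. The last assertion follows, since $N^{[1]}(r,Y\setminus U)$ is bounded by a multiple of $T$ that does not involve $Z$.
\end{proof}

\textit{End of the proof of Theorem \ref{main}.}
By Lemma \ref{firstorder}, choose a field $L$ of first order and a model with a morphism $\pi:Y\to X$. Shrink $U$ so that $\pi$ is smooth on it. The points $z$ with $f(z)\notin U$ contribute a fixed multiple of $T$, and we discard them. If $Z\subset X$ has codimension at least $2$, so has $\pi^{-1}(Z)\cap U$. Proposition \ref{codim2}, applied to its closure, proves $(1)$.

For $(2)$, note that $\pi^*D$ is reduced on $U$. If $g$ is a local equation, $g'$ is a regular function on the corresponding open subset of $U\times\mathbb A^s$, where $\mathbb A^s$ has coordinates $x_1',\dots,x_s'$. The multiple points of $f^*D$ are sent to the closed subset $\{g=g'=0\}$. A component of codimension $1$ of this subset has the form $\Gamma\times\mathbb A^s$, and a local equation $t$ of $\Gamma$ then divides $t'$. So $t'/t$ is holomorphic along the curve, which cannot meet $\Gamma$. The other components have codimension at least $2$. We conclude by Proposition \ref{codim2} for $Y\times\bP^s$, which is a model of the first order field $L(x_1',\dots,x_s')$ and does not depend on $D$. \qed

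\medskip
\textit{Proof of Corollary \ref{defect}.}
The theorem of An and Phuong \cite{AP} provides an integer $M$, depending only on $n$ and $d$, such that
\[ (q-n-2)\,T(r)\lex\sum_j\frac{N^{[M]}(r,D_j)}{\deg D_j}. \]
At most $n$ of the $D_j$ pass through any point. With $D=\sum D_j$, we get
\[ \sum_j\big(N^{[M]}(r,D_j)-N^{[1]}(r,D_j)\big)\leq nM\big(N^{[2]}(r,D)-N^{[1]}(r,D)\big). \]
Thus $C_d=n+2+nMC$ works. \qed

\subsection{Proof of Theorem \ref{transverse}}

Write $g'=\partial g$, and let $\nabla$ be the Lie derivative along $\partial$ on differential forms. If $v$ is transverse, its completed local ring is $k_v[[z]]$ with $\partial=d/dz$, where $k_v$ is the residue field. Residues will be taken with respect to $dz$. The free module $\Omega_{\cO_v/\bC}$ is $\nabla$-stable. The next lemma is in the spirit of the Painlev\'e--Kovalevskaya test.

\begin{lem}\label{residues}
Let $\theta\in L$. Only finitely many $c\in\bC^*$ occur as the residue of $\theta$ at a transverse valuation where $\theta$ has a simple pole.
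\end{lem}
\begin{proof}
We may assume that $\theta\notin\bC$. Put $u=1/\theta$, and write the linear relation of smallest order $m\geq 1$ between $du,du',du'',\dots$ in $\Omega_{L/\bC}$ as
\begin{equation}\label{relation}
\sum_{i=0}^m\beta_i\,u^{m-i}\,du^{(m-i)}=0,\qquad \beta_0=1,\quad\beta_i\in L.
\end{equation}
Let $v$ and $c$ be as in the statement. Then $u$ is a uniformizer, and $u'=1/c+ug$ with $g\in\cO_v$. The completion of $\Omega_{\cO_v/\bC}$ has a horizontal basis. As $\xi$ runs through the horizontal linear forms on it, the series $y=\xi(du)$ form a space of dimension $m$ over $k_v$ of solutions of
\[ \sum_i\beta_i\,u^{m-i}\,y^{(m-i)}=0. \]
This equation has therefore a basis of solutions in $k_v[[z]]$. By Fuchs' criterion the $\beta_i$ lie in $\cO_v$, and the roots of the indicial polynomial are the vanishing orders of the solutions. Now $y'=\xi(du')=gy+u\,\xi(dg)$, so no solution vanishes to order exactly $1$. Hence the value of the indicial polynomial at $1$ is nonzero, which means that
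\begin{equation}\label{unit}
\beta_m+\beta_{m-1}u'\in\cO_v^\times.
\end{equation}

Let $V$ be the affine variety whose ring is generated by $u,\dots,u^{(m+1)}$ and the $\beta_i,\beta_i'$. Each of our valuations has a center on $V$. If infinitely many $c$ occur, the closure of the set of these centers has an irreducible component $S$ on which $u'$ is not constant. Applying $\nabla$ to the left-hand side of \eqref{relation} gives a K\"ahler differential on $V$ which is generically zero. It pulls back to zero on a resolution of $V$. Restricting to a subvariety of this resolution which dominates $S$, we see that its image in $\Omega_{\bC(S)/\bC}$ is zero. As $u=0$ on $S$, this image is $(\beta_m+\beta_{m-1}u')\,du'$. So $\beta_m+\beta_{m-1}u'$ vanishes on $S$, contradicting \eqref{unit}.
\end{proof}

\textit{End of the proof of Theorem \ref{transverse}.}
Apply the lemma to $g'/g$ for $g\in L^*$, and to $\nabla\omega/\omega$ for a nonzero rational form $\omega$ of top degree. It shows that $v(g)$, and the order of $\omega$ at $v$, take finitely many values as $v$ runs through the transverse valuations. On the given model $Y_0$, the divisor of $\omega$ is defined by finitely many local equations. Hence the discrepancies over $Y_0$ of the transverse valuations are bounded by some integer $e$.

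Cover $Y_0$ by finitely many affine charts, and choose generators $y$ of their rings. Let $Y\to Y_0$ be a smooth projective model on which all the $y^{(j)}$ with $j\leq e$ define morphisms to $\bP^1$. Let $v$ be transverse, and take a chart containing its center. The corresponding $y^{(j)}$ lie in $\cO_v$, so for $j\leq e$ they are regular at the center of $v$ on $Y$. Let $\Lambda_j\subset\Omega_{\cO_v/\bC}$ be spanned by the $dy^{(i)}$ with $i\leq j$. Then $\Lambda_{j+1}=\Lambda_j+\nabla\Lambda_j$, and $\Lambda_0$ has colength at most $e$. So $\Lambda_e$ is $\nabla$-stable, and it equals $\Omega_{\cO_v/\bC}$ by Lemma \ref{poles}. Thus $v$ has discrepancy zero over the smooth variety $Y$, and its center is a divisor. \qed

\subsection{Proofs of Theorem \ref{ode} and Corollary \ref{stationary}}

If $f$ is differentially algebraic, Lemma \ref{firstorder} shows that $L=F$ is finitely generated, of first order with $s=0$. Let $Y\to X$ be a model given by Theorem \ref{transverse} for $\partial=d/dz$. It depends only on $X$ and the abstract differential field $L\supset\bC(X)$.

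Consider a prime divisor $\Gamma$ on any smooth model, with local equation $t$. After removing a proper closed subset of $\Gamma$, one of the following holds.
\begin{itemize}
\item The vector field $\partial$ has a pole. Then the derivative of some local coordinate is infinite on $\Gamma$, and $f$ does not meet $\Gamma$.
\item It is regular and $t$ divides $\partial t$. Again $f$ does not meet $\Gamma$.
\item The divisor is transverse and $\partial t$ is a unit. Then $f$ meets $\Gamma$ with multiplicity one.
\end{itemize}
In particular, assertion $(2)$ on $Y$ follows from assertion $(1)$.

Let $Z\subset Y$ have codimension at least $2$. Starting from $(Y_0,Z_0)=(Y,Z)$, let $Y_{i+1}$ be a resolution of the blow-up of $Z_i$ in $Y_i$. The components of the preimage of $Z_i$ are exceptional over $Y$, so they are not transverse. Hence $f$ meets this preimage only inside a closed subset $Z_{i+1}$ of codimension at least $2$ in $Y_{i+1}$. Put $\tilde Y=Y_k$. At every $z\in f^{-1}(Z)$, the length of $\tilde\Lambda_0/\Lambda_0$ is at least $k$.

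Suppose that $\ell_J(z)=\tilde\ell_{J'}(z)=0$. Then $\Lambda_J$ and $\tilde\Lambda_{J'}$ are $\nabla$-stable at $z$, and the first is contained in the second. They are equal by Lemma \ref{poles}, so $k\leq\sum_{j\leq J}\ell_j(z)\leq J\ell_1(z)$. This proves that
\[ N^{[1]}(r,Z)\leq N(r,\ell_J)+N(r,\tilde\ell_{J'})+\frac Jk\,N(r,\ell_1). \]
If $\Pi$ is the polar divisor of $\partial$ on $Y$, then $\nabla\Omega^1_Y\subset\Omega^1_Y(2\Pi)$, whence $\ell_1\leq 2n\,f^*\Pi$. Here $E=\tilde E=0$. Using Proposition \ref{key}, we make each of the three terms an arbitrarily small multiple of $T$ by choosing first $J$, then $k$, then $J'$. This proves Theorem \ref{ode}. \qed

\medskip
\textit{Proof of Corollary \ref{stationary}.}
By ergodicity, the algebraic relations between the derivatives of the generators of $\bC(X)$ are almost surely independent of the curve. So we get a single differential field $L$ and a single model $\pi:Y\to X$. By the ergodic theorem and the lemma on the logarithmic derivative, all characteristic functions are almost surely $O(r^2)$. For a divisor $\Gamma$ on $Y$, the divisor $f^*\Gamma$ thus has a finite density $\alpha(\Gamma)$, and $N(r,f^*\Gamma)=\frac\pi2\alpha(\Gamma)r^2+o(r^2)$.

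A stationary point set of density zero is almost surely empty. By Theorem \ref{ode}, almost every curve avoids a given subset of codimension $2$ of $Y$, and meets a given reduced divisor with multiplicity one. It also avoids $\Pi$, by the trichotomy above.

Lemma \ref{flux}, applied to logarithmic derivatives, shows that $\alpha$ factors through $\mathrm{Pic}(Y)$. By Crofton's formula $\alpha(B)$ is the mean value of $f^*c_1(B)$, so that $T_B=\frac\pi2\alpha(B)r^2+o(r^2)$. Thus $\alpha$ is a numerical class which is nonnegative on effective divisors, and it is movable by \cite{BDPP}. The sheaf $\Omega^1_Y$ has therefore a maximal destabilizing subsheaf $V$ with respect to $\alpha$ \cite{GKP}.

Since $\alpha(\Pi)=0$, the $\cO_Y$-linear map $V\to(\Omega^1_Y/V)(2\Pi)$ induced by $\nabla$ vanishes by comparison of slopes. A nonzero rational section $e$ of $\det V$ then satisfies $\nabla e=\theta e$ with $\theta\in L$. Almost every curve stays in the open set where $V$ is a subbundle and $\partial$ is regular. So $\theta$ has simple poles along it, whose residues are the multiplicities of $f^*\mathrm{div}(e)$. Lemma \ref{flux} gives $\alpha(\det V)=0$; this is a form of Bott's vanishing theorem. Consequently every subsheaf of $\Omega^1_Y$ has nonpositive degree.

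Let $D'=(\pi^*D)_{\mathrm{red}}$. In codimension one, $\pi^*\Omega^1_X(\log D)$ lies in $\Omega^1_Y(\log D')$. Its intersection with $\Omega^1_Y$ has therefore colength at most $1$ along each component of $D'$, and colength zero along other divisors. It follows that $\alpha(\pi^*(K_X+D))\leq\alpha(D')$. Since $f^*D'$ is almost surely reduced, $\alpha(D')$ is the density of $f^{-1}(D)$. \qed

\section{Appendix}

The growth argument in the following lemma is a simple case of one used for translation-invariant random entire functions in \cite{BGLS}.

\begin{lem}\label{flux}
Let $\theta$ be an ergodic stationary random meromorphic function on $\bC$, with $T(r,\theta)=O(r^2)$ almost surely. Assume that its poles $w$ are simple, with residues $n_w$, and that $\sum|n_w|\delta_w$ has finite density. Then the density $\rho$ of $\sum n_w\delta_w$ is zero.
\end{lem}
\begin{proof}
Almost surely $0$ is not a pole and $\sum_{|w|\leq r}|n_w|=O(r^2)$. The series
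\[ g(z)=\sum_w\frac{n_w\,z^2}{w^2(z-w)} \]
converges, the mean of $|g|$ on the disk of radius $r$ is $O(r\log r)$, and $h=\theta-g$ is entire. By subharmonicity, $M(r)=\max_{|z|\leq r}\log^+|h|$ is $O(r^2)$.

By the ergodic theorem, $\theta(rz)/r$ tends to $0$ in measure on bounded sets. So for large $r$ we have $|h|\leq r^2$ on all but a fraction $1/32$ of the disk of radius $2r$. The mean value inequality on disks of radius $r$ gives $M(r)\leq 2\log r+M(2r)/8$. Iterating, and using $M(r)=O(r^2)$, we find $M(r)=O(\log r)$. Hence $h$ is a polynomial.

On the unit disk we can now write
\[ \frac{\theta(rz)}{r}=\frac1{r^2}\sum_{|w|<2r}\frac{n_w}{z-w/r}+\frac1r\sum_{|w|\geq 2r}\frac{n_w\,(rz)^2}{w^2(rz-w)}+p_r(z), \]
where $p_r$ is a polynomial of bounded degree. By the ergodic theorem the first term tends to $\pi\rho\,\bar z$ in $L^1$. The second is holomorphic and uniformly bounded. The left-hand side tends to $0$ in measure, so the $p_r$ are bounded too. Passing to a subsequence, we conclude that $\pi\rho\,\bar z$ is holomorphic, that is, $\rho=0$.
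\end{proof}

\end{document}
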